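\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fn}{\mathfrak n}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\FM}{\mathcal FM}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[A Harnack Estimate and Type III Ricci Flows]{A Differential Harnack Estimate for Collapsing Ricci Flows and the Limits of Type III Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E20; Secondary 53E30, 53C23}

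\begin{abstract}
In this paper, we find a Harnack quantity for the conjugate heat equation under Ricci flows with local nilpotent symmetry. We use it to show that, in every dimension, all blow-down limits of a Type III Ricci flow on a closed manifold with diameter $O(\sqrt t)$ are expanding solitons. No symmetry, volume bound or curvature sign is assumed. We also show that such a flow collapses along one fixed Seifert fibration. As an application, a compact K\"ahler manifold that carries a Type III K\"ahler-Ricci flow has semiample canonical bundle.
\end{abstract}

\maketitle

\section{\textbf{Introduction}}

Differential Harnack estimates go back to P. Li and S.-T. Yau \cite{ly}. For the Ricci flow, one of their main uses is to show that rescaled limits are solitons. R. Hamilton's estimate \cite{ham93} does this under a positivity assumption on the curvature; for expanding solitons, see H.-D. Cao \cite{hcao} and B.-L. Chen and X.-P. Zhu \cite{cz00}. G. Perelman \cite{per} found a Harnack estimate for the conjugate heat equation that needs no curvature sign. X. Cao \cite{cao} placed it in a general family of Harnack quantities and obtained estimates for Type I solutions. Perelman's monotone quantities have since been used to show that Type I limits are shrinking solitons in all dimensions, by A. Naber \cite{naber}, X. Cao and Q. Zhang \cite{caozhang}, and J. Enders, R. M\"uller and P. Topping \cite{emt}.

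The corresponding question at infinite time is whether Type III limits are expanding solitons. Let $(M^n,g(t))$, $t\in[0,\infty)$, be a Ricci flow on a closed connected manifold with
\begin{equation}\label{hyp}
|Rm|\le \frac{C}{t},\qquad \diam(M,g(t))\le C\sqrt t\qquad (t\geq 1).
\end{equation}
If $g(t)/t$ does not collapse, its limits are Einstein, by work of Hamilton \cite{ham99} and of M. Feldman, T. Ilmanen and L. Ni \cite{fin}. If it collapses, the expander entropy of \cite{fin} tends to infinity. The expected limits, such as the Nil and Sol solitons, are then not gradient solitons.

J. Lott \cite{lott07,lott10} settled the question under \eqref{hyp} in dimension three, using an entropy for flows with local abelian symmetry. In higher dimensions collapse produces nilpotent symmetry, and the known results assume that the flow is invariant. S. Gindi and J. Streets \cite{gs} treated a four-dimensional case, Gindi \cite{gindi} treated bundles with zero curvature, and H. Wood \cite{wood} treated bundles over a circle. C. B\"ohm and R. Lafuente \cite{bl18} settled the homogeneous case. Lafuente and A. Thompson \cite{lt} studied the expected solitons, and they mention forthcoming work on the asymptotic problem.

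In the present paper, we answer the question under \eqref{hyp} in all dimensions. A \emph{blow-down limit} is a Ricci flow $(M_\infty,g_\infty(t))$, $t>0$, on a connected manifold, which is a smooth limit on compact sets of $\pi_i^*\big(t_i^{-1}g(t_it)\big)$. Here $t_i\to\infty$, and the $\pi_i$ are local diffeomorphisms into $M$ whose domains exhaust $M_\infty$. Exponential maps give such a limit along a subsequence of any sequence of times and base points. The definition also includes limits of covering spaces and the charts of Lott's groupoid limits. Our main theorem is the following.

\begin{theorem}\label{thm1}
Let $(M,g(t))$ be a Ricci flow on a closed manifold satisfying \eqref{hyp}. Then every blow-down limit is an expanding soliton. That is, for each $t>0$ and near each point there is a vector field $V$ with
$$Rc(g_\infty)+\frac12L_Vg_\infty+\frac1{2t}g_\infty=0 .$$
If $M_\infty$ is simply connected, then $V$ can be chosen globally.
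\end{theorem}

The proof also describes the flow itself. Nilpotent structures are recalled in section 3.

\begin{theorem}\label{thm2}
Under the same assumptions, $M$ has a nilpotent structure $\fn$, independent of time, all of whose orbits have dimension $k=\dim\fn\ge0$. The orbits are infranilmanifolds, and they are the fibers of a Seifert fibration $\pi:M\to Z$ over a closed orbifold. Moreover, the following hold as $t\to\infty$.
\begin{enumerate}
\item[(i)] There are $\fn$-invariant metrics that differ from $g(t)$ by $O(t^{-p})$ in $C^l$, for all $p$ and $l$.
\item[(ii)] There are positive rational numbers $b_1,\dots,b_k$, from a finite list depending only on $n$, such that the eigenvalues of $2t\,Rc$ converge uniformly to
$$b_1-1,\ \dots,\ b_k-1,\ -1,\ \dots,\ -1 .$$
In particular, with $m=n-\sum b_i$, we have $tR\to-m/2$ and $\Vol(g(t))=t^{m/2+o(1)}$.
\item[(iii)] There is $\delta>0$ such that $|v|^2_{g(t)}=O(t^{1-\delta})$ if $v$ is tangent to a fiber, while $|v|^2_{g(t)}=t^{1+o(1)}$ for all other vectors $v$.
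\end{enumerate}
\end{theorem}

A K\"ahler-Ricci flow exists for all time exactly when the canonical bundle $K_M$ is nef. The abundance conjecture predicts that $K_M$ is then semiample. We prove this for Type III flows, with no assumption on the diameter.

\begin{theorem}\label{thm3}
Let $(M,g(t))$, $t\in[0,\infty)$, be a K\"ahler-Ricci flow on a compact K\"ahler manifold with $|Rm|\le C/t$. Then $K_M$ is semiample. Its Iitaka fibration is a holomorphic Seifert fibration over a projective orbifold, and every reduced fiber is a finite unramified quotient of a complex torus.
\end{theorem}

Assuming that $K_M$ is semiample, V. Tosatti and Y. Zhang \cite{tz} proved the statement about the generic fiber, and they determined the singular fibers in complex dimension two.

The main tool is the Harnack quantity
$$P=2\triangle u-|\nabla u|^2+R-u+h$$
for the normalized flow, where $e^{-u}$ solves the conjugate heat equation. The new term $h$ is a convex function of the Gram matrix of the local Killing fields. For abelian symmetry, the integral of $P$ is Lott's entropy up to a constant. In general $h$ plays the role of the weighted volume of B\"ohm and Lafuente \cite{bl18,bl23}, from whom we take the idea of using a function with positive definite gradient. Our function is a Moreau-Yosida regularization (compare \cite{jost}). It stays within a bounded distance of the logarithm of the orbit volume even when the Lie algebra degenerates, and this is what allows us to treat every sequence of times.

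\begin{rema}
We do not claim that different sequences of times give isometric limits, although by Theorem \ref{thm2} they all give the same Ricci eigenvalues.
\end{rema}

The paper is organized as follows. In section 2, we construct $h$ and bound the brackets of Killing fields. In section 3, we derive the evolution equation of $P$. In section 4, we define the entropy and study the case in which it is almost constant. In section 5, we compare an arbitrary flow with invariant ones and prove Theorems \ref{thm1} and \ref{thm2}. In section 6, we prove Theorem \ref{thm3}.

\section{\textbf{A Convex Function and a Bracket Estimate}}

Let $\fn$ be a nilpotent Lie algebra of dimension $k$ with a fixed volume density, and let $\cP$ be the space of inner products on $\fn$. We identify a tangent vector at $G\in\cP$ with a $G$-self-adjoint endomorphism $A$ by means of the curve $G_r=G(e^{2rA}\cdot,\cdot)$, and we put $|A|^2=\tr A^2$. Then $\cP$ is a simply connected symmetric space and the curves $G_r$ are its geodesics. The curvature on a pair $A,A'$ is a negative multiple of $|[A,A']|^2$. The covariant derivative of a vector field $B$ is $\nabla_AB=dB(A)+[A,B]$.

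Let $c=(c_{ij}^l)$ be the structure constants in a $G$-orthonormal basis. For any endomorphism $A$, put
$$A\cdot c=A[\cdot,\cdot]-[A\cdot,\cdot]-[\cdot,A\cdot].$$
This defines a representation of $\mathfrak{gl}(\fn)$ that respects adjoints, and $A\cdot c=0$ means that $A$ is a derivation. If $A$ is diagonal with entries $a_i$, the Ricci endomorphism of the left-invariant metric $G$ satisfies (see \cite{lauret})
\begin{equation}\label{ric}
\langle Rc_G,A\rangle=\frac14\langle A\cdot c,c\rangle=\frac14\sum_{i,j,l}(a_l-a_i-a_j)(c_{ij}^l)^2 .
\end{equation}
The structure constants of $G_r$ are $e^{r(a_l-a_i-a_j)}c_{ij}^l$. Hence the function
$$h_0(G)=\frac12\ln\det G+\frac14|c|^2$$
satisfies
$$\nabla h_0=I+2Rc_G,\qquad \nabla^2h_0(A,A)=|A\cdot c|^2\ge0 .$$
Its gradient need not be positive definite. To correct this, we fix $\lambda>0$ and define
\begin{equation}\label{defh}
h(G)=\min_{G'\in\cP}\Big(h_0(G')+\frac1{2\lambda}d(G,G')^2\Big).
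\end{equation}
The function being minimized has Hessian at least $1/\lambda$. So the minimizer $G'$ is unique and depends smoothly on $G$. It is characterized by
\begin{equation}\label{prox}
G=G'(e^{2\lambda B}\cdot,\cdot),\qquad B=I+2Rc_{G'} .
\end{equation}
We put $q(G)=\langle I+2Rc_G-B,B\rangle$.

\begin{lemma}\label{convex}
The function $h$ has the following properties.
\begin{enumerate}
\item[(a)] It is convex, $\nabla h=B$, $q\geq0$ and $|B|\le|I+2Rc_G|$.
\item[(b)] We have $h=\frac12\ln\det G+\psi(c)$, where $\psi$ is a smooth $O(k)$-invariant function on $\Lambda^2(\mathbb R^k)^*\otimes\mathbb R^k$ depending only on $k$ and $\lambda$.
\item[(c)] If $q(G)=0$, then $B$ is a derivation, $B=I+2Rc_G$, and the list of eigenvalues of $B$ lies in a finite set $\mathcal B_k\subset\mathbb Q^k$.
\item[(d)] If $\nabla^2h(A,A)=0$, then $dB(A)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The expression in \eqref{defh} is jointly convex in $(G,G')$, so $h$ is convex. The first variation of distance gives $\nabla h=B$. Along the geodesic $G'_r=G'(e^{2rB}\cdot,\cdot)$ we have
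\begin{equation}\label{q}
q(G)=\int_0^\lambda\frac{d^2}{dr^2}h_0(G'_r)\,dr=\int_0^\lambda|B\cdot c|^2_{G'_r}\,dr\geq0 .
\end{equation}
The bound on $|B|$ follows.

(b) Definition \eqref{defh} makes sense for any skew-symmetric bracket, and the minimizer depends smoothly on the bracket. Evaluate it in a $G$-orthonormal basis.

(c) By \eqref{q}, $B$ is a derivation. So $G$ and $G'$ have the same structure constants in corresponding eigenbases, and $B=I+2Rc_G$. Consider the subspace of $\mathbb R^k$ given by the equations $a_l=a_i+a_j$ for those indices with $c_{ij}^l\neq0$. By \eqref{ric}, the list of eigenvalues of $B$ is the orthogonal projection of $(1,\dots,1)$ onto this subspace. There are finitely many such subspaces, and they are rational.

(d) Convexity gives $\nabla_AB=0$. Let $A'$ be the derivative of the minimizer in the direction $A$. Then $\nabla^2h(A,A)$ is the Hessian of the expression in \eqref{defh} in the direction $(A,A')$. Both terms of that expression are convex, so the Hessian of $d^2$ vanishes in this direction. By the second variation formula, the curvature term vanishes along the geodesic from $G'$ to $G$. At $G$ this says $[A,B]=0$. Hence $dB(A)=0$.
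\end{proof}

The next lemma is the reason for the regularization. The last step of its proof is the argument for the positivity of a nilsoliton derivation; compare J. Heber \cite{heber}, to whom the rationality argument in (c) is also due.

\begin{lemma}\label{positive}
Given $k$ and $K$, there are $\lambda,\sigma>0$ such that $B\geq\sigma I$ for every nilpotent Lie algebra of dimension $k$ and every $G$ with $|c|\le K$.
\end{lemma}

\begin{proof}
If not, there is a sequence of examples with $\lambda\to\infty$ in which the least eigenvalue of $B$ is at most $1/\lambda$. By Lemma \ref{convex}(a), $B$ is bounded. Let $c'$ denote the structure constants in a $G'$-orthonormal eigenbasis of $B$, with eigenvalues $b_1\le\dots\le b_k$. Since $\tr B=k-\frac12|c'|^2$, they are bounded too. By \eqref{prox},
$$|c'^{\,l}_{ij}|\,e^{\lambda(b_l-b_i-b_j)}\le K .$$
In the limit we obtain a nilpotent Lie algebra with orthonormal basis $e_i$ and structure constants $c'$, such that $B=I+2Rc$ is diagonal, $b_1\le0$, and $b_l\le b_i+b_j$ whenever $c'^{\,l}_{ij}\ne0$.

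Let $T=\ad e_1$. Since $T\cdot c'=0$ and $\tr[T,T^*]=0$, formula \eqref{ric} gives
$$\frac12|T^*\cdot c'|^2=\langle B,[T,T^*]\rangle=\sum_{j,l}(b_l-b_j)(c'^{\,l}_{1j})^2\le b_1|T|^2\le0 .$$
So $T^*$ is a derivation. Then $[T^*,T]=\ad(T^*e_1)$ is symmetric and nilpotent, hence zero. Thus $T$ is normal and nilpotent, hence zero. For a central vector $e_1$, formula \eqref{ric} gives $\langle Rc\,e_1,e_1\rangle\geq0$. So $b_1\geq1$, a contradiction.
\end{proof}

We will apply Lemma \ref{positive} to Gram matrices of Killing fields. These may be almost degenerate, but the bound on $|c|$ still holds.

\begin{lemma}\label{bracket}
Let $\fn$ be a nilpotent Lie algebra of Killing fields on a connected Riemannian $n$-manifold. At any point where $|Rm|\le\Lambda$, we have
$$|[X,Y]|\le C(n,\Lambda)\,|X|\,|Y|\qquad\text{for all }X,Y\in\fn .$$
\end{lemma}

\begin{proof}
All quantities are evaluated at the given point. The map
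$$\kappa:\fn\to\mathfrak{so}(n+1),\qquad\kappa(X)=\begin{pmatrix}\nabla X&X\\-X^T&0\end{pmatrix}$$
is injective. From $[X,Y]=\nabla_XY-\nabla_YX$ and $\nabla^2X=Rm*X$ we get
\begin{equation}\label{almost}
\big|\kappa([X,Y])+[\kappa(X),\kappa(Y)]\big|\le C|X||Y| .
\end{equation}
Give $\fn$ the inner product pulled back by $\kappa$. By \eqref{almost}, the symmetric part of $\ad X$ has norm at most $C|X|$. Since $\tr(\ad X)^2=0$, the skew part has the same norm. Hence $|\ad X|\le C|X|$.

Suppose that $|X|,|Y|\le1$. It suffices to bound $U=\kappa([X,Y])$. The matrices $S=i\kappa(X)$ and $T=i\kappa(Y)$ are Hermitian, and by the above
$$|[S,T]-U|\le C_1,\qquad|[S,U]|+|[T,U]|\le C_1|U| .$$
Diagonalize $S$, with eigenvalues $s_a$. By the second inequality, the entries $U_{ab}$ with $|s_a-s_b|\le2C_1$ carry at least three quarters of $|U|^2$.

Let $\gamma$ be the function with $\gamma(-\infty)=0$ whose derivative is the characteristic function of the $2C_1$-neighborhood of the spectrum of $S$. Then $0\le\gamma\le4(n+1)C_1$, and
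$$[\gamma(S),T]_{ab}=\theta_{ab}[S,T]_{ab},$$
where $0\le\theta_{ab}\le1$, and $\theta_{ab}=1$ if $|s_a-s_b|\le2C_1$. Therefore
$$\frac34|U|^2-C_1|U|\le\big|\langle[\gamma(S),T],U\rangle\big|\le|\gamma(S)|\,|[T,U]|\le C|U| ,$$
and $|U|\le C$.
\end{proof}

\begin{corollary}\label{generic}
In the situation of Lemma \ref{bracket}, there is a point at which no nonzero element of $\fn$ vanishes.
\end{corollary}

\begin{proof}
Take a point $x$ where the span $\cV$ of the fields has maximal dimension. Then $\cV$ is a smooth distribution near $x$. Suppose that $X\in\fn$ vanishes at $x$. Since $X$ is a section of $\cV$, the image of $\nabla X(x)$ lies in $\cV_x$. By Lemma \ref{bracket}, $\nabla_YX=[Y,X]=0$ at $x$ for all $Y\in\fn$, so the kernel contains $\cV_x$. As $\nabla X(x)$ is skew, it is zero. Hence $X=0$.
\end{proof}

\section{\textbf{Evolution Equation and the Harnack Estimate}}

From now on we use the time $s=\ln t$ and write $g(s)$ for the rescaled metric $g(t)/t$. The Ricci flow and the conjugate heat equation become
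\begin{equation}\label{flow}
\frac{\partial g}{\partial s}=-2Rc-g,\qquad\frac{\partial f}{\partial s}=-\triangle f+\Big(R+\frac n2\Big)f .
\end{equation}
For a positive solution $f$, put
$$u=-\ln f,\qquad E=Rc+\nabla^2u+\frac12g,\qquad\cL=\frac\partial{\partial s}+\triangle-2\nabla u\cdot\nabla .$$
Let $H=2\triangle u-|\nabla u|^2+R$. Perelman's identity, which is the case $\alpha=2$, $\beta=a=1$, $c=-1$, $b=d=\lambda=0$ of \cite[Lemma 2.1]{cao}, reads $\cL H=2|Rc+\nabla^2u|^2+H$ after rescaling. Also $\cL u=-|\nabla u|^2-R-\frac n2$. Subtracting gives the formula of \cite{fin},
\begin{equation}\label{FIN}
\cL(H-u)=2|E|^2 .
\end{equation}

We next recall the symmetries produced by collapse \cite{cfg}. Let $\FM$ be the orthonormal frame bundle of a closed manifold $(M,g)$, with its canonical metric. If $\FM$ is disconnected, metric statements refer to its two isometric components.

A (pure) \emph{nilpotent structure} is a locally constant sheaf $\fn$ of nilpotent Lie algebras of Killing fields with the following property. The natural lifts of these fields to $\FM$ are the local right-invariant fields along the fibers of an $O(n)$-equivariant fiber bundle $\FM\to\cY$, with nilmanifold fibers $\Gamma\backslash N$ and affine structure group. The lattice $\Gamma$ determines a locally constant density on $\fn$, which we use to define determinants.

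A tensor $T$ is \emph{invariant} if $L_XT=0$ for all local sections $X$ of $\fn$. If $g'$ is another invariant metric, then $(g^{-1}g')^{-1/2}$ identifies the two frame bundles and the two lifts of $\fn$. So we may use the same fibration for all invariant metrics. The Ricci flow preserves invariance, by uniqueness on the universal cover \cite{cz06}.

On the stalk at $x$ we have two quadratic forms,
$$G(X,X)=|X|^2(x),\qquad\hat G(X,X)=|X|^2(x)+|\nabla X|^2(x).$$
The second is the squared length of the lift of $X$, and it is positive definite. The first is positive definite on an open set $M_{\rm reg}$, which is nonempty by Corollary \ref{generic}.

Assume that $|Rm|\le\Lambda$. On $M_{\rm reg}$, Lemma \ref{bracket} gives $|c|\le K(n,\Lambda)$, and we fix $\lambda$ and $\sigma$ by Lemma \ref{positive}. We regard $h=h(G)$ as a function on $M_{\rm reg}$. It is invariant, because along an orbit $G$ changes by inner automorphisms, which have determinant one. We regard $B$ as a symmetric tensor on the tangent space $\cV\cong\fn$ of the orbit, extended by zero on $\cV^\perp$.

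At a point of $M_{\rm reg}$, choose a $G$-orthonormal basis $X_i$ of $\fn$ with $BX_i=b_iX_i$, and an orthonormal basis $e_\alpha$ of $\cV^\perp$. Let $a$ run over both kinds of indices, and put $A_a=\frac12G^{-1}\nabla_aG$. Define
\begin{equation}\label{Q}
Q=\frac12q(G)+\sum_\alpha\nabla^2h(A_\alpha,A_\alpha)+\sum_{i,\alpha,\beta}b_i\langle\nabla_\alpha X_i,e_\beta\rangle^2 ,
\end{equation}
where the Hessian is taken on $\cP$. By Lemmas \ref{convex} and \ref{positive}, all three terms are nonnegative.

\begin{lemma}\label{evh}
Let $g(s)$ and $f(s)>0$ be invariant solutions of \eqref{flow}. Then on $M_{\rm reg}$,
$$\Big(\frac\partial{\partial s}-\triangle\Big)h=-\frac12|B|^2-Q,\qquad\Big(\frac\partial{\partial s}-\nabla u\cdot\nabla\Big)h=-\langle B,E\rangle .$$
\end{lemma}

\begin{proof}
The gradient of $h$ on $\cP$ is $B$, so $\partial_sh=-\langle B,Rc+\frac12g\rangle$. For $X\in\fn$ we have $\nabla^2u(X,X)=\frac12\nabla|X|^2\cdot\nabla u$. Hence $\langle B,\nabla^2u\rangle=\nabla h\cdot\nabla u$, which proves the second formula.

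The tension field of the locally defined map $G:M_{\rm reg}\to\cP$ is $\frac12G^{-1}\triangle G-2\sum_aA_a^2$. Killing fields satisfy $\frac12\triangle|X|^2=|\nabla X|^2-Rc(X,X)$. The chain rule therefore gives
\begin{equation}\label{chain}
\triangle h=\sum_a\nabla^2h(A_a,A_a)+\sum_ib_i\Big(|\nabla X_i|^2-2\sum_a|A_aX_i|^2\Big)-\langle B,Rc\rangle .
\end{equation}
Since $[X_i,X_j]$ is tangent to the orbit, $\langle\nabla_\alpha X_i,X_j\rangle$ is symmetric in $i$ and $j$, and it equals $(A_\alpha)_{ij}$. So the mixed components of $|\nabla X_i|^2$ cancel $2\sum_\alpha|A_\alpha X_i|^2$.

Now apply \eqref{chain} to the orbit itself, on which $h$ is constant. It shows that the terms of the two sums with all indices tangent to the orbit add up to $\langle B,Rc_G\rangle$. Hence
$$\triangle h=Q-\frac12q(G)+\langle B,Rc_G-Rc\rangle .$$
The first formula follows, because $\langle B,I+2Rc_G\rangle=|B|^2+q(G)$.
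\end{proof}

We can now prove the Harnack estimate.

\begin{theorem}\label{harnack}
Let $g(s)$ and $f(s)>0$ be invariant solutions of \eqref{flow} on a closed manifold with $|Rm|\le\Lambda$. Let $u=-\ln f$ and
$$P=2\triangle u-|\nabla u|^2+R-u+h .$$
Then on $M_{\rm reg}$,
\begin{equation}\label{LP}
\cL P=2\Big|Rc+\nabla^2u+\frac12(g-B)\Big|^2+Q\geq0 .
\end{equation}
In particular, an upper bound for $P$ at one time holds at all earlier times.
\end{theorem}

\begin{proof}
We have $\cL=2(\partial_s-\nabla u\cdot\nabla)-(\partial_s-\triangle)$. So Lemma \ref{evh} gives $\cL h=-2\langle B,E\rangle+\frac12|B|^2+Q$. Adding \eqref{FIN} proves \eqref{LP}. By Lemma \ref{convex}(b), $P\to-\infty$ at the boundary of $M_{\rm reg}$, so the maximum principle applies.
\end{proof}

\section{\textbf{Entropy Formula and Almost Rigidity}}

Let $\chi$ be a smooth convex function that vanishes near $-\infty$. Then $\chi(P)$, extended by zero, is smooth on $M$. Define
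$$W(s)=\int_M\chi(P)f\,d\mu .$$
For every smooth function $\phi$ we have $\frac d{ds}\int\phi f\,d\mu=\int(\cL\phi)f\,d\mu$. So Theorem \ref{harnack} gives
\begin{equation}\label{dW}
\frac{dW}{ds}=\int_M\Big[\chi''(P)|\nabla P|^2+\chi'(P)\Big(2\big|E-\tfrac12B\big|^2+Q\Big)\Big]f\,d\mu\geq0 .
\end{equation}

Fix $\tau>0$ and constants $C_l$. We call an invariant solution $(g,f)$ of \eqref{flow} on a closed interval $I$ of length $\tau$ \emph{controlled} if $\int f\,d\mu=1$ and
\begin{gather}
\diam\le C_0,\qquad|\nabla^lRm|+|\nabla^l(u-\ln\Vol M)|\le C_l\quad(l\geq0),\label{c1}\\
\Big|\frac12\ln\det\hat G-\ln\Vol M\Big|\le C_0 .\label{c2}
\end{gather}
In this section constants depend only on $n$, $\tau$ and the $C_l$.

\begin{prop}\label{rigid}
One can choose $\chi$ and $C$ so that $0\le W\le C$ for all controlled solutions, and so that the following holds. For every $\delta>0$ there is $D_*>0$ such that, if $W$ increases by at most $D_*$ on $I$, then on $M\times I$ we have
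$$\hat G\le CG\qquad\text{and}\qquad|2Rc+g-B|+Q\le\delta .$$
\end{prop}

\begin{proof}
Let $\rho=(\det G/\det\hat G)^{1/2}$. Since $G\le\hat G$, we have $\rho\le1$ and $G\geq\rho^2\hat G$. By \eqref{c1}, \eqref{c2} and Lemma \ref{convex}(b),
\begin{equation}\label{Prho}
|P-\ln\rho|\le C .
\end{equation}

We first claim that $\max_M\rho$ has a uniform positive lower bound at every time. If not, take a sequence of counterexamples and pull the metrics back by exponential maps to a fixed small ball. A subsequence of the metrics converges smoothly. So do bases of the Killing algebras that are $\hat G$-orthonormal at the center. The limit is a nilpotent algebra of Killing fields with $\det G\equiv0$, contrary to Corollary \ref{generic}.

Hence there is a constant $\ell$ with $-\ell+2\le\max_MP\le\ell$. Choose $\chi$ to vanish on $(-\infty,-\ell-1]$, with $\chi''>0$ elsewhere. Then $0\le W\le C$.

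Write $o(1)$ for quantities that tend to zero uniformly with the increase of $W$. Where $P\geq-\ell-1$, the forms $G$ and $\hat G$ are comparable by \eqref{Prho}. There $h$, $B$, $Q$ and $P$ have bounded derivatives in space and time, by Lemma \ref{convex}(b) and the identity $\nabla^2X=Rm*X$. So the bracket in \eqref{dW} is uniformly Lipschitz on $M\times I$. By volume comparison, a ball of radius $r\le1$ has measure at least $r^n/C$ with respect to $f\,d\mu$. It follows that the bracket is $o(1)$ at every point.

In particular $|\nabla P|=o(1)$ where $P\geq-\ell$. Starting from a maximum point and using the diameter bound, we find that $P\geq-\ell$ on all of $M$. Hence $M_{\rm reg}=M$, $\hat G\le CG$, and
\begin{equation}\label{small}
\osc_MP+\big|E-\tfrac12B\big|+Q=o(1).
\end{equation}

It remains to show that $\nabla^2u=o(1)$. By Lemma \ref{evh},
$$\triangle h-\nabla u\cdot\nabla h=Q-\big\langle B,E-\tfrac12B\big\rangle=o(1).$$
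Multiply by the bounded function $h-\ln\Vol M$ and integrate against $f\,d\mu$. This gives $\int|\nabla h|^2f\,d\mu=o(1)$. As before, it follows that $\osc h=o(1)$, and so $\osc(H-u)=o(1)$.

Since $q(G)=o(1)$ and $|c|\le K$, Lemma \ref{convex}(c) and compactness show that the eigenvalues of $B$ are within $o(1)$ of the finite set $\mathcal B_k$. As $M$ is connected, $\osc\tr B=o(1)$. Taking the trace of $E-\frac12B$ gives $\osc(R+\triangle u)=o(1)$. Subtracting, we get
$$\osc\big(\triangle u-|\nabla u|^2-u\big)=o(1).$$
This function is at most $-\max u$ at a maximum of $u$, and at least $-\min u$ at a minimum. So $\osc u=o(1)$, and interpolation gives $\nabla^2u=o(1)$.
\end{proof}

\section{\textbf{Proof of Theorems \ref{thm1} and \ref{thm2}}}

For an invariant metric $\bar g$, let $\epsilon(\bar g)$ be the largest intrinsic diameter of a fiber of $\FM\to\cY$. We use the following form of the collapsing theory of K. Fukaya \cite{fuk} and of J. Cheeger, Fukaya and M. Gromov \cite{cfg}. See \cite{rong} for the case of bounded diameter, and \cite{jx} for the passage between structures on $M$ and on $\FM$.

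\begin{theorem}[Cheeger-Fukaya-Gromov]\label{CFG}
Let $g_i$ be metrics on a closed manifold with uniform bounds on the diameter and on $|\nabla^lRm|$ for each $l$. Along a subsequence, the frame bundles converge in the Gromov-Hausdorff sense to a closed manifold, of dimension $d$, say. There are metrics $\bar g_i$, invariant under nilpotent structures with $\dim\cY=d$, such that $\epsilon(\bar g_i)\to0$ and $\|\bar g_i-g_i\|_{C^l}\to0$ for each $l$.
\end{theorem}

\begin{lemma}\label{average}
Let $\bar g$ be an invariant metric and let $\epsilon=\epsilon(\bar g)$. There is a linear projection $T\mapsto T^{\rm av}$ onto invariant tensors which commutes with $\bar\nabla$ and satisfies
$$\|T^{\rm av}\|_{C^l}\le\|T\|_{C^l},\qquad\|T-T^{\rm av}\|_{C^l}\le C_{l,p}\,\epsilon^p\|T\|_{C^{l+p}} .$$
The constants depend only on $n$, $l$, $p$ and the type of $T$.
\end{lemma}

\begin{proof}
A tensor is an $O(n)$-equivariant function on $\FM$. It is invariant exactly when it is constant on the fibers of $\FM\to\cY$. Average it over these fibers with respect to the Haar probability measure.

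The action of $O(n)$ and the flows of the standard horizontal vector fields commute with the lifts of Killing fields. They therefore map fibers to fibers and preserve these measures. So averaging preserves equivariance and commutes with $\bar\nabla$. The gradient of $T$ on $\FM$ is at most $C\|T\|_{C^1}$, which gives the case $p=1$. For larger $p$, apply this case repeatedly to $T-T^{\rm av}$, whose average is zero.
\end{proof}

We will follow the given flow by a sequence of invariant flows, all with the same nilpotent structure. A comparison with averaged metrics is also used in dimension three by Lott \cite{lott26}.

\begin{proof}[Proof of Theorem \ref{thm2}]
By \eqref{hyp} and Shi's estimates \cite{shi}, the rescaled metrics $g(s)$, $s\geq1$, have bounded diameter and satisfy $|\nabla^lRm|\le\Lambda_l$. Let $d$ be the \emph{least} dimension of a Gromov-Hausdorff limit of their frame bundles as $s\to\infty$. Apply Theorem \ref{CFG} to a sequence of times that realizes $d$.

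Let $s_0$ be a late time in this sequence, to be chosen in Step 4. Let $\fn$ be the nilpotent structure and $\bar g_0$ the invariant metric at that time. The constants in Steps 1 to 4 do not depend on $s_0$.

\medskip\noindent\emph{Step 1. The invariant flows.}
Fix $\tau>0$ so that every solution of \eqref{flow} starting with $|Rm|\le\Lambda_0+1$ exists for time $\tau$ with $|Rm|\le2\Lambda_0+2$. Put $s_j=s_0+j\tau$ and $I_j=[s_j,s_{j+1}]$.

Suppose that we have an invariant metric $\bar g_j$ and a metric $g_j$ isometric to $g(s_j)$, starting with $g_0=g(s_0)$. Put
$$\eta_j=\|g_j-\bar g_j\|_{C^2},\qquad\epsilon_j=\epsilon(\bar g_j),$$
and assume that $\eta_j\le\eta_*$ and $\epsilon_j\le\epsilon_*$ for small constants $\eta_*,\epsilon_*$. On $I_j$, let $\bar g(s)$ be the solution of \eqref{flow} starting from $\bar g_j$. Let $\bar g(s)+v(s)$ be the normalized Ricci-DeTurck flow with background $\bar g(s)$ starting from $g_j$. It is isometric to $g(s)$, and
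$$\frac{\partial v}{\partial s}=(\bar g+v)^{ab}\bar\nabla_a\bar\nabla_bv-v+\overline{Rm}*v+\bar\nabla v*\bar\nabla v ,$$
where the contractions depend smoothly on $v$. The standard maximum principle estimates for this equation \cite{shi,simon} do not involve the injectivity radius. For small $\eta_*$ they give existence on $I_j$ and
\begin{equation}\label{dt}
\|v(s)\|_{C^0}\le C\eta_j,\qquad\|v(s_{j+1})\|_{C^l}\le C_l\eta_j .
\end{equation}
Define
$$g_{j+1}=\bar g(s_{j+1})+v(s_{j+1}),\qquad\bar g_{j+1}=\bar g(s_{j+1})+v(s_{j+1})^{\rm av}.$$
The form $\hat G$ changes by a bounded factor on $I_j$. So Lemma \ref{average} gives
\begin{equation}\label{eta}
\eta_{j+1}\le C\epsilon_j\eta_j .
\end{equation}
We take $\epsilon_*$ so small that $\eta_{j+1}\le\eta_j/2$.

The construction can be continued as long as $\epsilon_j\le\epsilon_*$. It produces a piecewise smooth family $\bar g(s)$ whose jump at $s_{j+1}$ is at most $C_l\eta_j$ in $C^l$, and $\sum\eta_j\le2\eta_*$. By \eqref{dt} and the same standard estimates, the diameter of $\bar g(s)$, all derivatives of its curvature, and all derivatives of $v$ are uniformly bounded.

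\medskip\noindent\emph{Step 2. The base does not collapse.}
Give $\cY$ the metric for which $(\FM,\bar g_j)\to\cY$ is a Riemannian submersion. It has bounded diameter, and its sectional curvature is bounded below by O'Neill's formula. So its volume is bounded above.

We claim that its volume is also bounded below, once $\epsilon_*$ and $\eta_*$ are small and $s_0$ is large. Otherwise we would have a sequence of such quotients with volume, $\epsilon_j$ and $\eta_j$ tending to zero, at times tending to infinity. A subsequence would converge to an Alexandrov space of dimension less than $d$. This space would also be a limit of frame bundles of $g(s)$, contrary to the choice of $d$. We now fix $\epsilon_*$ and $\eta_*$.

The volume of a fiber of $\FM\to\cY$ is $(\det\hat G)^{1/2}$. Its logarithm has bounded gradient on $M$, since $\nabla^2X=Rm*X$. The coarea formula now gives \eqref{c2} at time $s_j$, and hence on $I_j$.

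\medskip\noindent\emph{Step 3. The total increase of the entropy.}
Suppose that $\epsilon_j\le\epsilon_*$ for all $j<J$. Solve the conjugate heat equation for $\bar g(s)$ backwards from $f=1/\Vol M$ at time $s_J$, keeping the measure $f\,d\mu$ unchanged at the jumps. The solution is invariant, because its average solves the same problem.

We check \eqref{c1}. Apply the parabolic Harnack inequality on balls lifted by the exponential map, and chain these balls using the diameter bound. Together with the maximum principle and $\int f\,d\mu=1$, this shows that $f\Vol M$ lies between two positive constants on $[s_j,s_j+\tau/4]$. These constants do not depend on the data at $s_{j+1}$. Interior estimates then give \eqref{c1} at $s_j$. The jump changes $u$ by $O(\eta_{j-1})$ in every $C^l$, and Schauder estimates with these terminal data give \eqref{c1} on $I_{j-1}$. On $I_{J-1}$ the terminal data are constant. So $(\bar g,f)$ is controlled on each $I_j$, uniformly in $j$ and $J$.

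Let $D_j\geq0$ be the increase of $W$ on $I_j$. Since $|B|\le C$, the jump of $P$ at $s_{j+1}$ is at most $C\eta_j$ on $M_{\rm reg}$. The same is then true of the jump of $W$. As $0\le W\le C$, we conclude that
\begin{equation}\label{sum}
\sum_{j<J}D_j\le C .
\end{equation}

\medskip\noindent\emph{Step 4. The fibers shrink.}
Take $\delta=\sigma/2$ in Proposition \ref{rigid}, and call $I_j$ good if $D_j\le D_*$. By \eqref{sum}, at most $C/D_*$ intervals are not good. On a good interval we have $\hat G\le CG$. Since $\partial_s\bar g=-(2Rc+\bar g)$ and $B\geq\sigma$ on $\cV$, we also have
$$\frac{\partial G}{\partial s}\le-\frac\sigma2G .$$
On any interval, $G$ and $\hat G$ change by bounded factors. At a jump they change by a factor of at most $1+C\eta_j$. If $J>C/D_*$, every interval is within a bounded number of steps of a good one, so $\hat G\le CG$ throughout. It follows that
\begin{equation}\label{decay}
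\hat G(s)\le Ce^{-\sigma(s-s_0)/2}\,\hat G(s_0)
\end{equation}
on $M\times[s_0,s_J]$. This bound is trivial if $J\le C/D_*$.

Thus $\epsilon_J\le C'e^{-\sigma J\tau/4}\epsilon_0$, where $C'\geq1$ is independent of $J$ and $s_0$. Choose $s_0$ so late that $\eta_0\le\eta_*$ and $C'\epsilon_0\le\epsilon_*$. By induction, the construction continues forever.

Letting $J\to\infty$ along a subsequence, we obtain $f$ on $[s_0,\infty)$ with $\sum_jD_j<\infty$. So $D_j\to0$. Proposition \ref{rigid} now gives, for $\bar g(s)$,
\begin{equation}\label{limit}
\hat G\le CG,\qquad\sup_M\big(|2Rc+\bar g-B|+Q\big)\to0\quad\text{as }s\to\infty .
\end{equation}

\medskip\noindent\emph{Step 5. Removing the diffeomorphisms.}
Call a family of tensors \emph{negligible} if it is $O(e^{-ps})$ in $C^l$ for all $p$ and $l$. The $C^l$ norm defined by $\bar g(s)$ changes by a bounded factor at each step. So it does not matter whether we use these norms or those of a fixed metric.

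By \eqref{eta} and \eqref{decay}, $\eta_j\le Ce^{-aj^2}$ for some $a>0$. By \eqref{dt} and interpolation, $v$ is negligible, and hence so is the DeTurck vector field. We have $g(s)=\Psi_s^*(\bar g(s)+v(s))$, where $\Psi_s$ is, up to sign, the flow of that vector field. So $\Psi_s$ converges smoothly to a diffeomorphism $\Psi_\infty$, faster than any exponential. Therefore $g(s)-\Psi_\infty^*\bar g(s)$ is negligible. We replace $\fn$ and $\bar g(s)$ by their pullbacks under $\Psi_\infty$. This proves (i).

\medskip\noindent\emph{Step 6. Conclusion.}
By \eqref{limit}, $G$ is positive definite everywhere. So all orbits have dimension $k$, and $O(n)$ acts on $\cY$ with finite stabilizers $O_y$. Put $Z=\cY/O(n)$. Let $\Sigma$ be a small slice at $y\in\cY$, and let $\tilde U\subset\FM$ be its preimage. Then the projection $\pi:M\to Z$ is given locally by
\begin{equation}\label{seifert}
\tilde U/O_y\to\Sigma/O_y .
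\end{equation}
Here $\tilde U\to\Sigma$ is a nilmanifold bundle, and $O_y$ acts freely on $\tilde U$ by fiberwise affine maps. This is the asserted Seifert fibration.

Since $q(G)\to0$, the eigenvalues of $B$ on $\cV$ approach the finite set $\mathcal B_k$ uniformly. They are continuous apart from jumps that tend to zero. So they converge to a single element $(b_i)$ of $\mathcal B_k$, and $b_i\geq\sigma$. Now (ii) follows from \eqref{limit} and $\frac d{dt}\Vol=-\int R\,d\mu$.

The first part of (iii) follows from \eqref{decay}. Let $\xi$ be a nonzero covector that annihilates $\cV$. Its dual vector lies in the kernel of $B$, so \eqref{limit} gives $|\xi|_{\bar g(s)}=e^{o(s)}$. Hence every vector outside $\cV$ has $\bar g(s)$-length at least $e^{o(s)}$. The upper bound follows from \eqref{limit} and $B\geq0$.
\end{proof}

Now we can finish the proof of the main theorem.

\begin{proof}[Proof of Theorem \ref{thm1}]
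By rescaling, it suffices to consider $g_\infty=g_\infty(1)$. It is also a limit of pullbacks of the invariant metrics $\bar g(\ln t_i)$. On a small ball in $M_\infty$, choose bases of the pulled back Killing algebras that are $\hat G$-orthonormal at the center, and pass to a limit. By \eqref{limit}, we obtain a $k$-dimensional nilpotent algebra $\fn_\infty$ of Killing fields with $G>0$ and
$$2Rc+g_\infty=B,\qquad Q=0,\qquad B\geq\sigma\text{ on }\cV .$$

All three terms in \eqref{Q} vanish. The last one shows that $\cV^\perp$ is integrable, because $\langle[e_\alpha,e_\beta],X_i\rangle=-2\langle\nabla_\alpha X_i,e_\beta\rangle$. Let $U$ be a small leaf of $\cV^\perp$, and let $N$ be the simply connected group of $\fn_\infty$. The local action identifies a neighborhood of $U$ with an open subset of $N\times U$. The metric there is the orthogonal sum of a metric on $U$ and left-invariant metrics $G_y$ on the slices $N\times\{y\}$.

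By Lemma \ref{convex}(c), $B(G_y)$ is a derivation. By Lemma \ref{convex}(d), it does not depend on $y\in U$. So it generates a one-parameter group of automorphisms of $N$, acting on the first factor of $N\times U$. Its generator $V_0$ satisfies $L_{V_0}g_\infty=2B$, since both sides are left-invariant and agree on $\{e\}\times U$. Hence $V=-\frac12V_0$ solves the soliton equation.

Two local solutions $V$ differ by a Killing field. The metric $g_\infty$ is real analytic \cite{kot}, so its local Killing fields form a locally constant sheaf \cite{nomizu}. A local solution can therefore be continued uniquely along any path. If $M_\infty$ is simply connected, this gives a global solution.
\end{proof}

\section{\textbf{On the K\"ahler-Ricci Flow}}

In this section $M$ is a compact K\"ahler manifold of complex dimension $\nu$, with complex structure $J$ and initial K\"ahler form $\omega_0$. We use the following special case of the diameter estimate of B. Guo, D. H. Phong, J. Song and J. Sturm \cite{gpss,gpss2}; see also V. Guedj and T. D. T\^o \cite{gt}. For each constant $A$, the K\"ahler metrics $\omega$ with
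\begin{equation}\label{gpss}
\int_M\omega\wedge\omega_0^{\nu-1}\le A,\qquad\frac{\omega^\nu}{\int_M\omega^\nu}\le A\,\omega_0^\nu
\end{equation}
have uniformly bounded diameter.

\begin{proof}[Proof of Theorem \ref{thm3}]
We first verify \eqref{hyp}. Put $\phi=\ln(\omega(t)^\nu/\omega_0^\nu)$ and $\bar\phi=\frac1t\int_0^t\phi$. Since $t|\partial_t\phi|=t|R|\le C$, we have $|\phi-\bar\phi|\le C$. The flow equation gives
$$\omega(t)=\omega_0-2t\,{\rm Ric}(\omega_0)+2t\,i\partial\bar\partial\bar\phi .$$
So $\triangle_{\omega_0}\bar\phi\geq-C$ for $t\geq1$. By Green's formula, $\max\bar\phi$ exceeds the mean of $\bar\phi$ with respect to $\omega_0^\nu$ by at most $C$. By Jensen's inequality,
$$\max\phi\le\ln\int_Me^\phi\omega_0^\nu+C .$$
Thus the metrics $\omega(t)/t$ satisfy \eqref{gpss}, and Theorem \ref{thm2} applies. We return to the notation of its proof.

The tensor $J$ is parallel for $g(s)$, so all its $C^l$ norms with respect to $\bar g(s)$ are bounded. By Lemma \ref{average} and \eqref{decay}, it differs from its average at time $s$ by a negligible tensor. So $J$ is a smooth limit of invariant tensors, and it is therefore invariant. By Theorem \ref{thm2}(iii), $J\cV=\cV$. Hence $\cV^{1,0}$ is spanned by the holomorphic fields $X-iJX$, $X\in\fn$, and the orbits form a holomorphic foliation.

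In \eqref{seifert}, the slice $\Sigma$ thus has a complex structure for which $\tilde U\to\Sigma$ is a proper holomorphic submersion. This makes $Z$ a complex orbifold. The fibers of $\tilde U\to\Sigma$ are K\"ahler nilmanifolds, so $\fn$ is abelian \cite{bg}. The fields of $\fn$ are then globally defined on $\tilde U$, and the fibers are complex tori.

The canonical bundle of $\tilde U$ is trivial on each fiber. By Grauert's theorem, after shrinking $\Sigma$ it has a nowhere vanishing holomorphic section $\Omega$. The product of the translates of $\Omega$ under $O_y$ trivializes a power of $K_M$ over $\tilde U/O_y$. Holomorphic transition functions are constant on the fibers of $\pi$. Hence $K_M^r=\pi^*\mathcal A$ for some $r\geq1$ and some line bundle $\mathcal A$ on $Z$.

Give $K_M$ the Hermitian metric defined by the volume form of $\bar g(s)$. For $X\in\fn$, the function $L_X\Omega/\Omega$ is holomorphic, and so it is constant on each fiber. Since the volume form is invariant, $X\ln|\Omega|^2$ is constant on each fiber too. It vanishes at a maximum of $|\Omega|$ on the fiber. So $|\Omega|$ is constant along the fibers, and the metric on $K_M^r$ descends to a smooth orbifold metric on $\mathcal A$.

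The pullback of its curvature form differs negligibly from $-r$ times the Ricci form of $g(s)$. On $\cV^\perp$ we have $Rc=-\frac12g+o(1)$ by \eqref{limit}. So for large $s$ the curvature of $\mathcal A$ is positive. By Baily's embedding theorem \cite{baily}, $\mathcal A$ is ample. Therefore $K_M$ is semiample. Since $\pi$ has connected fibers, it is the Iitaka fibration.
\end{proof}

\end{document}
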